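\documentclass[a4paper,12pt]{amsart}
\usepackage[a4paper, hmargin=3cm, vmargin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm, lmodern}
\usepackage[colorlinks, linkcolor=blue, citecolor=red]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\f}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\h}{\operatorname{H}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\cores}{\operatorname{Cores}}
\newcommand{\sep}{\mathrm{sep}}
\renewcommand{\tilde}{\widetilde}

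\title{Massey products, $p$-curvature and finitely generated fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be any odd prime. We prove that a finitely generated field of characteristic~$0$ satisfies the Massey Vanishing Conjecture modulo~$p$ if and only if it is a number field. The ``if'' part is a theorem of Harpaz and Wittenberg. We also show that the conjecture fails for the function field of every $p$-adic curve, and of every variety of dimension at least~$2$ in characteristic~$0$.

The counterexamples have the form $\langle a,c,\ldots,c\rangle$, with $p$ copies of~$c$, and they survive all extensions of degree prime to~$p$. The obstruction is local: it lies at a single $p$-adic Gauss valuation. We find it by estimating the $p$-curvature of a unipotent $(\varphi,\Gamma)$-module with respect to two different norms.
\end{abstract}
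\maketitle

\section{Introduction}

Let $F$ be a field with absolute Galois group $G_F$, and let $p$ be a prime. To classes $\chi_1,\ldots,\chi_n\in \h^1(G_F,\f_p)$ one attaches their {\em Massey product}
\[ \langle \chi_1,\ldots,\chi_n\rangle\subset \h^2(G_F,\f_p)\, . \]
It is {\em defined} if it is non-empty, and it {\em vanishes} if it contains~$0$. After the work of Hopkins and Wickelgren~\cite{HoW}, Min\'a\v{c} and T\^an proposed the {\em Massey Vanishing Conjecture} (\cite{MT17}, \cite{MT16}): for $n\ge 3$, every defined product should vanish.

This is true for $n=3$ (\cite{Ma}, \cite{EM}, \cite{MT16}), and for $n=4$ and $p=2$ (\cite{MS}). It is true when $F$ contains a primitive $p$-th root of unity and $F^\times/F^{\times p}$ is finite (\cite{Qu}, \cite{Ps}). For number fields, the case $n=4$, $p=2$ was settled in~\cite{GMT}, and Guillot and Min\'a\v{c}~\cite{GM} extended its group-theoretic part to odd primes. Harpaz and Wittenberg~\cite{HW} then proved the conjecture for number fields in full.

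Very recently, Min\'a\v{c}, T\^an and Tho~\cite{MTT} showed that the conjecture is false in general, for $n=4$ and $p$ odd. Their fields are function fields of products of Severi--Brauer varieties. They have transcendence degree $2p$ over any given field containing a primitive $p$-th root of unity~$\zeta_p$, or $2(p-1)$ over $\Q(\zeta_p)$. These authors ask for which fields the conjecture does hold, and in particular how many variables must be added to a number field before it fails. Our main result answers this for finitely generated fields of characteristic~$0$, at every odd prime.

\begin{thm}\label{thm-fg}
Let $p$ be an odd prime, and let $F$ be a finitely generated field of characteristic~$0$. The following are equivalent.
\begin{enumerate}
\item $F$ is a number field.
\item Every defined mod $p$ Massey product of length $n\ge 3$ over $F$ vanishes.
\item Every defined mod $p$ Massey product $\langle a,c,\ldots,c\rangle$ over $F$, with $p$ copies of $c$, vanishes over some finite extension of $F$ of degree prime to~$p$.
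\end{enumerate}
\end{thm}

The implication (1) $\Rightarrow$ (2) is the theorem of~\cite{HW}, and (2) $\Rightarrow$ (3) is obvious. Our contribution is (3) $\Rightarrow$ (1), which is a special case of the next statement. There is no assumption on roots of unity.

\begin{thm}\label{thm-function}
Let $p$ be an odd prime, let $K$ be a field of characteristic~$0$, and let $F/K$ be a finitely generated extension of transcendence degree~$r$. Suppose that
\begin{enumerate}
\item[(i)] $r\ge 2$, or
\item[(ii)] $r=1$, and $K$ has a discrete valuation of residue characteristic~$p$.
\end{enumerate}
Then there are $a,c\in\h^1(G_F,\f_p)$ such that $\langle a,c,\ldots,c\rangle$, with $p$ copies of~$c$, is defined, and does not vanish over any finite extension of $F$ of degree prime to~$p$.
\end{thm}

Thus the function field of a complex variety satisfies the conjecture modulo~$p$ exactly when the dimension is at most~$1$. The conjecture also fails for some fields whose absolute Galois group is a pro-$p$ group. Both facts are recorded in Corollary~\ref{coro-final}.

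The number of copies of $c$ is significant. When $\zeta_p\in F$, a defined product $\langle a,c,\ldots,c\rangle$ of length at least $3$ with fewer than $p$ copies always vanishes (Remark~\ref{rmk-short}). The same bound appears in~\cite{GM}, where a vanishing criterion is given for products whose outer entries are repeated fewer than $p$ times.

\[ \star\star\star \]

The proof in~\cite{MTT} is global, and rests on counting the degrees of a resultant. Ours is local. Over a $p$-adic field the conjecture holds, and it is asked in~\cite{GM} how much of the good behaviour of these fields persists elsewhere. We show that Massey vanishing can be lost once a variable is added to the residue field.

\begin{thm}\label{thm-local}
Let $p$ be an odd prime. Let $\cF$ be the completion, for the Gauss valuation, of one of the following fields.
\begin{enumerate}
\item[(G)] $C(x,y)$, where $C$ is a complete, algebraically closed valued field of characteristic $0$ and residue characteristic~$p$.
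\item[(A)] $k(y)(x)$, where $k$ is a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic~$p$, and $y$ is a primitive $p^N$-th root of unity, with $N\ge 2$ large enough in terms of~$k$.
\end{enumerate}
Then the Massey product of Kummer classes
\[ \big\langle (1-x)(1-xy^p),\ \underbrace{x,\ldots,x}_{p}\big\rangle \]
is defined over $\cF$, and does not vanish over any finite extension of $\cF$ of degree prime to~$p$.
\end{thm}

In particular this product is a counterexample over $\mathbb{C}(x,y)$, for each odd~$p$. The fields of Theorem~\ref{thm-function} all embed in fields $\cF$ as above, in such a way that the example can be pulled back to them.

Here is the idea of the proof. If the product vanished, we would have a unipotent Galois representation, and hence a $(\varphi,\Gamma)$-module in characteristic~$p$. The group $\Gamma$ has generators $\gamma$ and $\tau$, which behave like derivations in the directions $x$ and~$y$. The matrix of $\gamma$ is close to a Jordan block. This forces the matrix of $\tau$ to be nearly constant along its diagonals, whatever the unknown entries of the representation. We then form a difference analogue $\Omega$ of the $p$-curvature of~$\tau$, and estimate it for two norms. Comparing the estimates in the corner determines the diagonals of $\tau$ to first order, and shows that one of them is a non-zero logarithmic derivative. Comparing them on that diagonal shows that it is an exact derivative. In characteristic $p$ it cannot be both.

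Several of the tools are classical. The $(\varphi,\Gamma)$-modules are those of Fontaine~\cite{Fo}, extended to imperfect residue fields by Andreatta~\cite{An} and Scholl~\cite{Scholl}. Our normal form is modelled on the use of the operator $\psi$ by Cherbonnier and Colmez~\cite{CC}. For $p$-curvature, see~\cite{Katz}. Products of the shape $\langle a,c,\ldots,c\rangle$ were studied by Sharifi~\cite{Sh}, and again in~\cite{LLSWW}. We prove nothing about the prime~$2$, or about Massey products over fields of positive characteristic.

\[ \star\star\star \]

Section~\ref{sec-prelim} collects preliminaries, including the reason why our products are defined. Sections~\ref{sec-frames} to~\ref{sec-curvature} are semilinear algebra in characteristic~$p$, and prove that a certain system of matrices cannot exist. In Section~\ref{sec-translation} we pass to Galois groups and prove Theorem~\ref{thm-local}. Function fields are treated in Section~\ref{sec-global}.

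\section{Notation \& Preliminaries}\label{sec-prelim}

From now on $p$ is an odd prime, and
\[ n=p+1\, . \]

\subsection{Massey products}
For a ring $R$, let $\U(R)$ be the group of upper triangular matrices over $R$ with $1$'s on the diagonal, with rows and columns numbered $0,\ldots,n$. The entry $(i,l)$ lies on the {\em $d$-th diagonal} if $l-i=d$. Let $\overline{\U}(\f_p)$ be the quotient of $\U(\f_p)$ obtained by forgetting the entry $(0,n)$.

We use Dwyer's description~\cite{Dw}. The product $\langle\chi_1,\ldots,\chi_n\rangle$ is defined if and only if there is a continuous homomorphism $G_F\to\overline{\U}(\f_p)$ with first diagonal $(\chi_1,\ldots,\chi_n)$. It vanishes if and only if there is such a homomorphism to $\U(\f_p)$. When a primitive $p$-th root of unity $\zeta_p\in F$ is given, we write $\chi_h$ for the Kummer character of $h\in F^\times$.

\subsection{A family of defined products}
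The following construction is standard; compare~\cite{Sh}.

\begin{lem}\label{lem-defined}
Let $c\colon G_F\to\f_p$ be a non-zero character which lifts to $\tilde c\colon G_F\to\Z/p^2$. Let $F_c/F$ be the extension cut out by $c$, and let $a=\cores(g)$ for some $g\in\h^1(G_{F_c},\f_p)$. Then $\langle a,c,\ldots,c\rangle$, with $p$ copies of $c$, is defined.
\end{lem}

\begin{proof}
Let $J_m$ be the unipotent Jordan block of size $m$ over $\f_p$. Then $J_p$ has order $p$, and $J_{p+1}$ has order $p^2$. The representation $V$ given by $J_p^{\,c}$ is the regular representation of $\Gal(F_c/F)$. By Shapiro's Lemma,
\[ \operatorname{Ext}^1_{G_F}(V,\f_p)\cong\h^1(G_{F_c},\f_p)\, , \]
and restriction to the fixed line of $V$ corresponds to $\cores$. So $g$ yields a unipotent representation $\rho_0$ of size $p+1$, with first diagonal $(a,c,\ldots,c)$ and lower right block $J_p^{\,c}$. The representation $\rho_1=J_{p+1}^{\,\tilde c}$ has $J_p^{\,c}$ as its upper left block. Gluing $\rho_0$ and $\rho_1$ along this block gives a homomorphism to $\overline{\U}(\f_p)$.
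\end{proof}

\begin{rmk}\label{rmk-short}
Suppose that $\zeta_p\in F$, that $c\neq0$, and that $a\smile c=0$. Then $a$ is a corestriction from $F_c$. The representation $\rho_0$ does not use $\tilde c$, and it shows that the products with fewer than $p$ copies of $c$ vanish. See also~\cite[\S5]{MT16}.
\end{rmk}

\subsection{Valued fields}
All valuations are real valued. The {\em Gauss valuation} of a polynomial is the minimum of the valuations of its coefficients; it extends to rational functions. We shall use this form of the Grunwald--Wang theorem, due to Saltman.

\begin{thm}[{\cite[Theorem 2.1 and \S5]{Sal}}]\label{thm-saltman}
Let $L$ be a valued field of characteristic $0$, with completion $\widehat L$. For $p$ odd and $m\geq 1$, the restriction map $\h^1(G_L,\Z/p^m)\to\h^1(G_{\widehat L},\Z/p^m)$ is onto.
\end{thm}

\subsection{A lemma on derivations}
Let $R$ be a commutative $\f_p$-algebra with a derivation $\partial$ such that $\partial^p=\partial$. For $\Theta\in R$, Jacobson's formula~\cite{Ja} is the identity of operators
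\begin{equation}\label{eq-jacobson}
(\partial+\Theta)^p-(\partial+\Theta)=\Theta^p+\partial^{p-1}(\Theta)-\Theta\, ,
\end{equation}
where the right-hand side acts by multiplication.

On the field $\f_p(s,t)$ put $\partial=s\,\frac{d}{ds}$ and $\partial_t=t\,\frac{d}{dt}$. For $1\le k\le p-1$ and $l\geq 0$, define
\[ b_k=\frac1{1-t}+\frac{s^k}{1-s^pt}\, ,\qquad A_l=\sum_{k=1}^{p-1}k^{-l}\,t^k\,b_k^p\, ,\qquad \omega=\sum_{k=1}^{p-1}\frac{\partial b_k}{b_k}\, . \]
Finally, let
\[ \ell(X)=\frac{1}{1-X^p}\sum_{k=1}^{p-1}\frac{X^k}{k}\in\f_p(X)\, . \]

\begin{lem}\label{lem-omega}
We have $A_1=\ell(t)+\ell(s^pt)$, $\ \partial A_l=0$ and $\partial_tA_{l+1}=A_{l}$. Moreover
\[ \omega\ne0\qquad\text{and}\qquad \omega-\partial^{p-1}(\omega)=\omega^p\, . \]
\end{lem}

\begin{proof}
The first three identities are immediate. We have
\[ \frac{\partial b_k}{b_k}=\frac{k\,s^k(1-t)}{1-s^pt+s^k(1-t)}\, , \]
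so the expansion of $\omega$ in powers of $s$ begins with $(1-t)s$. If $b=\prod_k b_k$, then $\partial+\omega=b^{-1}\circ\partial\circ b$ is equal to its own $p$-th power. Now apply~\eqref{eq-jacobson}.
\end{proof}

\section{Frames}\label{sec-frames}

This section states the algebraic theorem which is proved in the next three. It involves a small error $\eta>0$. The error is needed only for case (A) of Theorem~\ref{thm-local}, and can be ignored on a first reading.

Let $E$ be a field of characteristic $p$ with a valuation $w$. Let $s,t$ be a $p$-basis of $E$, with $w(s)=w(t)=0$. Each $z\in E$ is then uniquely a sum
\[ z=\sum_{0\le k,j<p} z_{(k,j)}\, ,\qquad z_{(k,j)}\in t^ks^jE^p\, . \]
The derivations $\partial_t$ and $\partial$ extend to $E$, and multiply $z_{(k,j)}$ by $k$ and $j$ respectively. Let $\pi\in E^p$ have valuation $1/p$, and put
\[ \mu=\pi^p\, ,\qquad q=1+\mu\, . \]
Let $\gamma$ and $\tau$ be automorphisms of $E$ which preserve $w$ and satisfy
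\[ \gamma(t)=qt\, ,\quad \gamma(s)=s\, ,\qquad \tau(t)=t\, ,\quad\tau(s)=qs\, . \]
They preserve each summand $t^ks^jE^p$. We call these data an {\em $\eta$-frame} if the following hold for all $z\in E$ and all indices.
\begin{enumerate}
\item[(F1)] $w(z_{(k,j)})\ge w(z)-\eta$.
\item[(F2)] Both $\gamma(z)-z-\mu\,\partial_tz$ and $\tau(z)-z-\mu\,\partial z$ have valuation at least $w(z)+2-\eta$.
\item[(F3)] The numbers $w(b_k)$ and $w(\omega)$ lie in $[-\eta,\eta]$.
\end{enumerate}

Write $\varphi$ for the $p$-th power map, applied to matrices entry by entry. A {\em solution} over an $\eta$-frame is a triple $\Phi,G,T\in\U(E)$ with the following properties.
\begin{enumerate}
\item[(S1)] $G\,\gamma(\Phi)=\Phi\,\varphi(G)$ and $T\,\tau(\Phi)=\Phi\,\varphi(T)$.
\item[(S2)] Let $\gamma$ and $\tau$ act on the space $D=E^{n+1}$ of columns by $v\mapsto G\gamma(v)$ and $v\mapsto T\tau(v)$. Then $\tau\gamma=\gamma^{1+P}\tau$ on $D$, where $P$ is either $0$ or a power of $p$ with $P\ge1/\eta$.
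\item[(S3)] $w(\Phi_{01}-\mu^{-1}A_1)\ge0$, and for $1\le i<n$ we have
\[ \Phi_{i,i+1}=0\, ,\qquad G_{i,i+1}=1\, ,\qquad T_{i,i+1}=0\, . \]
\end{enumerate}

\begin{thm}\label{thm-algebraic}
There is $\eta_0>0$, depending only on $p$, such that no $\eta$-frame with $\eta\le\eta_0$ admits a solution.
\end{thm}

Until the end of Section~\ref{sec-curvature}, we fix a solution and assume that $\eta$ is small enough in terms of~$p$. We write $r\gtrsim r'$ if $r\ge r'-C\eta$ for a constant $C$ depending only on~$p$. For real $r$, we write $z=O(\mu^r)$ if $w(z)\gtrsim r$. An operator {\em raises a valuation by $r$} if, for every vector, it increases this valuation by an amount $\gtrsim r$. We put
\[ E^h=\ker\partial=\bigoplus_k t^kE^p\, . \]

\begin{lem}\label{lem-basic}
\begin{enumerate}
\item On $E$, the operators $\gamma-1$ and $\tau-1$ raise $w$ by $1$.
\item On $E^h$, the operator $\tau-1$ raises $w$ by $p$.
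\item If $(\gamma-1)z$ and $(\tau-1)z$ are $O(\mu^r)$, and $z_{(0,0)}=O(\mu^{r-1})$, then $z=O(\mu^{r-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
By (F1), the derivations lower $w$ by at most $\eta$, so (1) follows from (F2). Then (2) follows from (F1) and the identity $(\tau-1)(t^kz^p)=t^k((\tau-1)z)^p$.

For (3), note that $(\gamma-1)z_{(k,j)}$ is a component of $(\gamma-1)z$, so it is $O(\mu^r)$. If $k\ne0$, its valuation is $w(z_{(k,j)})+1$, by (F2). If $j\ne0$ we argue in the same way with~$\tau$.
\end{proof}

\section{A normal form}\label{sec-normal}

For $B\in\U(E)$, the triple
\[ B^{-1}\Phi\,\varphi(B)\, ,\qquad B^{-1}G\,\gamma(B)\, ,\qquad B^{-1}T\,\tau(B) \]
again satisfies (S1) and (S2). Suppose that $l-i\ge2$, and write $(\Phi_{il})_{(0,0)}=u^p$. Take for $B$ the elementary matrix with $-u$ in position $(i,l)$. This replaces $\Phi_{il}$ by $\Phi_{il}-u^p+u$, and all other positions affected lie on higher diagonals. The new $(0,0)$-component has valuation at least $w(u^p)/p-\eta$. After finitely many such steps, this valuation is at least $-2\eta$.

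We do this on each diagonal in turn, starting with the second; (S3) is not affected. So we may assume that
\begin{equation}\label{eq-normal}
(\Phi_{il})_{(0,0)}=O(1)\qquad\text{for all } i<l\, .
\end{equation}
On the first diagonal, this holds by (S3).

\begin{prop}\label{prop-bounds}
Let $i<l$ and $d=l-i$.
\begin{enumerate}
\item $G_{il}$ and $T_{il}$ are $O(1)$ if $d=1$, and $O(\mu^{-(d-2)/p})$ if $d\ge2$.
\item If $i\ge1$, then $\Phi_{il}=O(\mu^{-(d-1)})$.
\item $\Phi_{0l}=\mu^{-l}A_l+O(\mu^{-(l-1)})$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(\sigma,M,\epsilon)$ stand for $(\gamma,G,1)$ or $(\tau,T,0)$. The entry $(i,l)$ of (S1) reads
\begin{equation}\label{eq-entry}
(\sigma-1)\Phi_{il}+M_{il}-M_{il}^p=\sum_{i<m<l}\big(\Phi_{im}M_{ml}^p-M_{im}\,\sigma(\Phi_{ml})\big)\, .
\end{equation}
We use the following consequence of (F1): if $r\ge0$ and $z^p=z_{(0,0)}+O(\mu^{-r})$, then $z=O(\mu^{-r/p})$. Indeed, $p\,w(z)\gtrsim\min(w(z),-r)$.

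If $d=1$, the sum is empty. Taking $(0,0)$-components gives (1), while (2) and (3) are contained in (S3).

Now let $d\ge2$, and argue by induction. For $m\le l-2$, the factors of $\Phi_{im}M_{ml}^p$ are $O(\mu^{-(m-i)})$ and $O(\mu^{-(l-m-2)})$. For every $m$, the factors of $M_{im}\sigma(\Phi_{ml})$ are $O(\mu^{-(m-i-1)})$ and $O(\mu^{-(l-m-1)})$. Since $M_{l-1,l}=\epsilon$, we obtain
\[ (\sigma-1)\Phi_{il}+M_{il}-M_{il}^p=\epsilon\,\Phi_{i,l-1}+O(\mu^{-(d-2)})\, . \]
Take $(0,0)$-components and use~\eqref{eq-normal}. This gives $M_{il}^p=(M_{il})_{(0,0)}+O(\mu^{-(d-2)})$, whence (1). It follows that
\[ (\sigma-1)\Phi_{il}=\epsilon\,\Phi_{i,l-1}+O(\mu^{-(d-2)})\, . \]
If $i\ge1$, the right-hand side is $O(\mu^{-(d-2)})$, and Lemma~\ref{lem-basic}(3) gives (2). If $i=0$, then (F2) and Lemma~\ref{lem-omega} show that
\[ (\sigma-1)(\mu^{-l}A_l)=\epsilon\,\mu^{-(l-1)}A_{l-1}+O(\mu^{-(l-2)})\, . \]
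So we get (3) by applying Lemma~\ref{lem-basic}(3) to $\Phi_{0l}-\mu^{-l}A_l$.
\end{proof}

\section{The matrix $T$}\label{sec-T}

Let $e_0,\ldots,e_n$ be the canonical basis of $D$. We define two valuations on $D$ by
\[ w_1\Big(\sum z_le_l\Big)=\min_l\Big(w(z_l)-\frac lp\Big)\, ,\qquad w_2\Big(\sum z_le_l\Big)=\min_l\big(w(z_l)-l\big)\, . \]
For a matrix $M$, put $w_1(M)=\min_{i,l}\big(w(M_{il})+(l-i)/p\big)$. Then $w_1(MM')\ge w_1(M)+w_1(M')$, where $M'$ may be a matrix or a column. Let
\[ \nu=\min\big(1,\,w_1(T-1)\big)\, ,\qquad \tilde T_{il}=\pi^{l-i}\,T_{il}\, ,\qquad \theta_d=\tilde T_{n-d,n}\quad(1\le d\le n)\, . \]
So $w(\tilde T_{il})\ge\nu$ for $i<l$, and $\theta_1=0$. We now show that $T$ is determined, to first order, by its last column.

\begin{prop}\label{prop-toeplitz}
We have $\nu\gtrsim2/p$, and
\begin{align*}
\tilde T_{il}&=\theta_{l-i}+O(\mu^{\nu+1/p})&&\text{for }1\le i<l\le n\, ,\\
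\tilde T_{0l}&=G_{01}\,\theta_{l}+O(\mu^{\nu+1/p})&&\text{for }1\le l<n\, .
\end{align*}
\end{prop}

\begin{proof}
Write $G=1+G_1+G_2$, where $G_1$ is supported on the first diagonal and $G_2$ on the higher ones. By Proposition~\ref{prop-bounds},
\[ w_1(G_1)\gtrsim 1/p\, ,\qquad w_1(G_2)\gtrsim2/p\, ,\qquad\nu\gtrsim1/p\, . \]
Hence the operators $\gamma-1$ and $\tau-1$ on $D$ increase $w_1$ by at least $1/(2p)$. By (S2), the operator $\tau\gamma-\gamma\tau$ is either $0$, or $(\gamma-1)^P\gamma\tau$ with $P\geq 1/\eta$. Evaluating it on the $e_l$, we find that the matrix
\[ T\tau(G)-G\gamma(T)=(TG-GT)+T\big(\tau(G)-G\big)-G\big(\gamma(T)-T\big) \]
has $w_1\ge2$.

By Lemma~\ref{lem-basic}, we have $w_1(\gamma(T)-T)\gtrsim1+\nu$ and $w_1(\tau(G_2)-G_2)\gtrsim1+2/p$. The only entry of $G_1$ which $\tau$ can move is $G_{01}$. By~\eqref{eq-entry},
\[ G_{01}^p-G_{01}=(\gamma-1)\Phi_{01}=A_0+O(\mu)\, . \]
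Applying $\partial$ gives $\partial G_{01}=O(\mu)$, so that $(\tau-1)G_{01}=O(\mu^2)$.

Since $\nu\le1$, these estimates give $w_1(TG-GT)\gtrsim\nu+2/p$. The same bound clearly holds for $TG_2-G_2T$, so it holds for $TG_1-G_1T$. For $i<l<n$, the entry $(i,l+1)$ of this last matrix is $T_{il}-G_{i,i+1}T_{i+1,l+1}$. Therefore
\[ \tilde T_{il}=G_{i,i+1}\,\tilde T_{i+1,l+1}+O(\mu^{\nu+1/p})\, , \]
and the two formulas follow.

In particular $\tilde T_{01}=O(\mu^{2/p})$. The other $\tilde T_{il}$ with $i<l$ satisfy the same bound, by (S3) and Proposition~\ref{prop-bounds}. Thus $\nu\gtrsim2/p$.
\end{proof}

\section{The $p$-curvature}\label{sec-curvature}

Consider the following additive operator on $D$:
\[ \Omega=(\tau-1)(\tau-q)(\tau-q^2)\cdots(\tau-q^{p-1})\, . \]
Each factor raises $w_1$ by $\nu$, so
\begin{equation}\label{eq-omega1}
\Omega\text{ raises }w_1\text{ by }p\nu\, .
\end{equation}

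To study $w_2$ we use a second basis, formed by the columns $f_l=\sum_i\Phi_{il}e_i$ of~$\Phi$. By (S1),
\begin{equation}\label{eq-tauf}
\tau(f_l)=\sum_{i\le l}T_{il}^p\,f_i\, .
\end{equation}
By Proposition~\ref{prop-bounds}, the entries of $\Phi$ on the $d$-th diagonal are $O(\mu^{-d})$, and the same is then true of $\Phi^{-1}$. So $w_2(\sum z_lf_l)$ equals $\min_l(w(z_l)-l)$, up to an error $C\eta$. Put $D^h=\bigoplus_lE^hf_l$. This subspace is stable under $\tau$, by~\eqref{eq-tauf}.

\begin{lem}\label{lem-omega2}
The operator $\Omega$ raises $w_2$ by $p-1+p\nu$. Moreover, for $v\in D^h$,
\[ w_2\big(\Omega v+\mu^{p-1}(\tau-1)v\big)\gtrsim w_2(v)+p+p\nu\, . \]
\end{lem}

\begin{proof}
We have $w(T_{il}^p)\ge p\nu-(l-i)$ for $i<l$. Together with~\eqref{eq-tauf} and Lemma~\ref{lem-basic}(2), this shows that $\tau-1$ raises $w_2$ by $p\nu$ on $D^h$. Recall that $p\nu\gtrsim2$.

We have $D=\bigoplus_{j=0}^{p-1}s^jD^h$, and by (F1) the projections lower $w_2$ by at most $C\eta$. For $v\in D^h$,
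\[ (\tau-q^{i})(s^jv)=s^j\big(q^j(\tau-1)v+(q^j-q^{i})v\big)\, . \]
So $\tau-q^i$ preserves $s^jD^h$. On this subspace it raises $w_2$ by $1$, and by $p\nu$ when $i=j$. This proves the first statement.

On $D^h$, the operator $\tau-q^i$ differs from $-i\mu$ by an operator which raises $w_2$ by~$2$. As $(p-1)!=-1$, we get
\[ (\tau-q)\cdots(\tau-q^{p-1})v=-\mu^{p-1}v+v'\, , \]
with $v'\in D^h$ and $w_2(v')\gtrsim w_2(v)+p$. It remains to apply $\tau-1$. Its effect on $\mu^{p-1}$ is negligible: since $\mu$ is a $p^2$-th power, we have $\tau(\mu)/\mu=1+O(\mu^{p^2})$.
\end{proof}

We now compare the two estimates in the corner. Put $\delta=(p-1)/p^2$, so that $0<\delta<1/p$.

\begin{prop}\label{prop-corner}
We have $\nu\gtrsim1$ and $\theta_{p-1}=-\mu\,\omega+O(\mu^{1+\delta})$.
\end{prop}

\begin{proof}
Let $v=f_n-\mu^{-n}A_nf_0\in D^h$. Proposition~\ref{prop-bounds} gives $w_2(e_n-v)\gtrsim1-n=-p$, and so $w_2(v)\gtrsim-n$. Apply the first part of Lemma~\ref{lem-omega2} to $e_n-v$, and the second to $v$. We find
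\[ w_2\big(\Omega e_n+\mu^{p-1}(\tau-1)v\big)\gtrsim p\nu-1\, . \]
On the other hand, \eqref{eq-omega1} gives $w_1(\Omega e_n)\gtrsim p\nu-1-1/p$. Let $z$ be the coefficient of $e_0$ in $(\tau-1)v$. On the line $Ee_0$ both $w_1$ and $w_2$ agree with $w$, so $\mu^{p-1}z=O(\mu^{p\nu-1-1/p})$. In other words,
\[ \mu^nz=O(\mu^{p(\nu+\delta)})\, . \]

By~\eqref{eq-tauf},
\[ z=T_{0n}^p+\sum_{i=1}^{p}T_{in}^p\,\Phi_{0i}-(\tau-1)(\mu^{-n}A_n)\, . \]
Here $\mu^nT_{in}^p\Phi_{0i}=\theta_{n-i}^p(A_i+O(\mu))$. The action of $\tau$ on $\mu$ is again negligible. As $p\delta<1$, we obtain
\[ \theta_n^p+\sum_{d=1}^p\theta_d^p\,A_{n-d}-(\tau-1)A_n=O(\mu^{p(\nu+\delta)})\, . \]
By the definition of $A_l$, the left-hand side is
\[ \theta_n^p+\sum_{k=1}^{p-1}k^{-n}t^k\Big(b_k\sum_{d=1}^pk^d\theta_d-(\tau-1)b_k\Big)^p\, . \]
Separate the components by (F1), and extract $p$-th roots. Using (F2), (F3) and $\theta_1=0$, we get $\theta_n=O(\mu^{\nu+\delta})$ and
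\begin{equation}\label{eq-fourier}
\sum_{d=2}^pk^d\,\theta_d=\mu\,\frac{\partial b_k}{b_k}+O(\mu^{\nu+\delta})\qquad(1\le k\le p-1)\, .
\end{equation}

The square matrix $(k^d)$ is invertible over $\f_p$. So $w(\theta_d)\gtrsim\min(1,\nu+\delta)$ for every $d$. By Proposition~\ref{prop-toeplitz}, the same bound holds for all $\tilde T_{il}$ with $i<l$. Thus $\nu\gtrsim\min(1,\nu+\delta)$. As $\eta$ is small compared with $\delta$, this forces $\nu\gtrsim1$.

Finally, add up the equations~\eqref{eq-fourier}. For $2\le d\le p$, the sum $\sum_kk^d$ is $-1$ if $d=p-1$, and $0$ otherwise. This gives the formula for $\theta_{p-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-algebraic}]
Identify $D/Ee_0$ with $R=E[S]/(S^{n})$, by letting $\pi^{n-d}e_{n-d}$ correspond to $S^d$. Then $w_1$ becomes the minimum of the valuations of the coefficients. Extend $\partial$ to $R$ by $\partial S=0$, and put
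\[ \Theta=\mu^{-1}\sum_{d=1}^{p}\theta_dS^d\, . \]
Since $\nu\gtrsim1$, the coefficients of $\Theta$ are $O(1)$. We also have $\tau(\pi)/\pi=1+O(\mu^p)$. By Proposition~\ref{prop-toeplitz} and (F2), the operator induced on $R$ by $\tau-q^j$ therefore differs from $\mu(\partial+\Theta-j)$ by one which raises $w_1$ by $1+1/p$.

Take the product over $j$, and use~\eqref{eq-jacobson}. We obtain, coefficient by coefficient,
\[ \Omega(1)=\mu^p\big(\Theta^p+\partial^{p-1}(\Theta)-\Theta\big)+O(\mu^{p+1/p})\, . \]
The term $\Theta^p$ is divisible by $S^p$. So, by Proposition~\ref{prop-corner} and Lemma~\ref{lem-omega}, the coefficient of $S^{p-1}$ in $\Omega(1)$ is
\[ \mu^p\big(\omega-\partial^{p-1}(\omega)\big)+O(\mu^{p+\delta})=\mu^p\omega^p+O(\mu^{p+\delta})\, . \]

This is the coefficient of $\pi^2e_2$ in $\Omega(\pi^ne_n)$. By Lemma~\ref{lem-omega2},
\[ w_2\big(\Omega(\pi^ne_n)\big)\gtrsim\frac np-n+2p-1\, ,\qquad\text{while}\qquad w_2(\pi^2e_2)=\frac2p-2\, . \]
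So the same coefficient is $O(\mu^{p+1-1/p})$. We conclude that $p\,w(\omega)\gtrsim\delta$. For small $\eta$, this contradicts (F3).
\end{proof}

\begin{rmk}
Suppose that we kept only the second summand of $b_k$. Then $\partial b_k/b_k=k$, so $\omega=0$, and~\eqref{eq-fourier} is solved by $\theta_p=\mu$, the other $\theta_d$ being~$0$. This is why the first entry in Theorem~\ref{thm-local} needs two factors.
\end{rmk}

\section{Translation into Galois theory}\label{sec-translation}

Let $\cF$ be as in Theorem~\ref{thm-local}. Choose compatible systems of $p$-power roots of $x$ and of $y$, and a compatible system $(\zeta_{p^j})$ of primitive roots of unity. In case (A) we take $y^{1/p^j}=\zeta_{p^{N+j}}$. Let $\cF_\infty$ be the extension of $\cF$ generated by all these roots, and put
\[ H=G_{\cF_\infty}\, ,\qquad\Gamma=\Gal(\cF_\infty/\cF)\, . \]
The group $\Gamma$ is pro-$p$. Let $\gamma\in\Gamma$ fix the roots of $y$ and of unity, and multiply $x^{1/p^j}$ by $\zeta_{p^j}$. Let $\tau\in\Gamma$ fix the roots of $x$, and multiply $y^{1/p^j}$ by $\zeta_{p^j}$. In case (A), this means that $\tau$ has cyclotomic character $1+p^N$; such an element exists when $N$ is large. We have
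\[ \tau\gamma=\gamma^{1+P}\tau\, , \]
with $P=0$ in case (G), and $P=p^N$ in case (A).

\subsection{Tilting}
We recall what we need from~\cite[\S3]{Sch}. Let $\bC$ be the completed algebraic closure of $\cF$, with valuation ring $\cO$ and maximal ideal $\m$. Its tilt $\bC^\flat$ is the set of compatible systems of $p$-power roots in $\bC$. It is a complete, algebraically closed valued field of characteristic $p$, with valuation ring $\cO^\flat$ and maximal ideal $\m^\flat$. The group $G_\cF$ acts on it continuously, by isometries. Let $t,s,q\in\cO^\flat$ be the chosen systems of roots of $x$, $y$ and~$1$, and put
\[ \mu=q-1\, ,\qquad\pi=\mu^{1/p}\, . \]
We normalize the valuation $w$ of $\bC^\flat$ by $w(\mu)=1$. The map $z\mapsto z^\sharp$ which sends a system to its first term is multiplicative. It induces an equivariant ring isomorphism $\cO^\flat/\pi^{p-1}\cong\cO/p$, which sends $\pi$ to $\zeta_p-1$.

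The completion $\widehat\cF_\infty$ is a perfectoid field, and the action of $H$ on $\bC^\flat$ identifies $H$ with the absolute Galois group of the tilt $\widehat\cF_\infty^{\,\flat}$. Adjoining a variable with all its $p$-power roots to a perfectoid field, and completing for the Gauss valuation, commutes with tilting; one sees this on the valuation rings modulo~$p$. We can therefore describe $\widehat\cF_\infty^{\,\flat}$ as the completed perfection of a complete, $\Gamma$-stable subfield~$E$, as follows.

In case (G), let $E$ be the Gauss completion of $C^\flat(s,t)$.

In case (A), let $\kappa$ be the residue field of $k$. The tilt of the completion of $k(\zeta_{p^\infty})$ is the completed perfection of a finite separable extension $X$ of $\kappa(\!(q-1)\!)$, which is stable under the Galois action. This is the field of norms, and it does not depend on $N$. We have $s=q^{1/p^N}$, and we let $E$ be the Gauss completion of $X^{1/p^N}(t)$.

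In both cases $E^{\sep}\subset\bC^\flat$ is stable under $G_\cF$, and $H=\Gal(E^\sep/E)$.

Now let $\cF'/\cF$ be finite, of degree prime to $p$. Then $G_{\cF'}$ maps onto $\Gamma$, and $H'=H\cap G_{\cF'}$ has index $[\cF':\cF]$ in $H$. The group $\Gamma=G_{\cF'}/H'$ acts on the field $E'=(E^\sep)^{H'}$.

\begin{prop}\label{prop-frame}
Let $\eta>0$. In case {\rm(A)}, suppose that $N$ is large in terms of $k$ and $\eta$. Then for every $\cF'$ as above, $(E',w,s,t,\pi,\gamma,\tau)$ is an $\eta$-frame.
\end{prop}

\begin{proof}
We may assume that $\eta<1$. We first treat $E$. In both cases $s,t$ is a $p$-basis, $\pi\in E^p$, and $\gamma,\tau$ act on $s,t$ as required.

We make a remark about (F2), say for $\tau$. Suppose that $\partial$ lowers $w$ by at most $\eta/2$. For $z\ne0$ the condition says that $\tau(z)/z-1-\mu\,\partial z/z$ has valuation at least $2-\eta$. So it is stable under products, quotients, limits, and sums whose valuation is the minimum of the valuations of the terms.

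In case (G), the remark reduces (F2) to the constants, $s$ and $t$, for which it is obvious. The residues of $s$ and $t$ are algebraically independent over the residue field of $C^\flat$, so (F1) and (F3) hold with no error.

In case (A), identify $X^{1/p^N}$ with $X$ by $\varphi^N$. This identifies $(E,s,t)$ with a triple which does not depend on $N$, and $w$ with $p^{-N}$ times a fixed valuation. The projections $z\mapsto z_{(k,j)}$ are bounded, being endomorphisms of a finite-dimensional vector space over the complete field $E^p$. The elements $b_k$ and $\omega$ are fixed and non-zero. So for large $N$, (F1) and (F3) hold, even with $\eta/2$ in place of~$\eta$.

Write $X=\kappa'(\!(\xi)\!)$ and $s=Q(\xi)$, where $Q$ is a power series with $Q'\ne0$. Under our identification, $\tau$ acts on $X$ through a Galois automorphism which tends to $1$ as $N\to\infty$. So for large $N$ it fixes $\kappa'$, and $\tau(\xi)=\xi+h$ with $w(h)>w(Q'(\xi))$. From $Q(\xi+h)=s+\mu s$ and $\partial\xi=s/Q'(\xi)$ we get
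\[ w(h)=1-w(Q'(\xi))\, ,\qquad w(h-\mu\,\partial\xi)\ge2-3\,w(Q'(\xi))\, . \]
Since $w(\xi)$ and $w(Q'(\xi))$ tend to $0$, (F2) holds for $\tau$ and $\xi$ when $N$ is large. It is obvious for $\gamma$ and $\xi$, and for both automorphisms on $\kappa'$ and $t$. By the remark, it holds on all of~$E$.

We turn to $E'$. Its degree over the complete field $E$ is prime to $p$. So this degree is the product $ef$ of the ramification index and the residue degree, and the residue extension is separable. Multiplying $e$ elements which represent the cosets of the value group by lifts of a residue basis, we get a basis $(u_\alpha)$ of $E'/E$ with
\[ w\Big(\sum z_\alpha u_\alpha\Big)=\min_\alpha w(z_\alpha u_\alpha)\qquad(z_\alpha\in E)\, . \]
For every $m$, the family $(u_\alpha^{p^m})$ is a basis of the same kind.

Let $\sigma$ be $\gamma$ or $\tau$. It acts trivially on $E^\times$ modulo principal units. Hence $\sigma^f$ is trivial on the residue field of $E'$, and $\sigma^{ef}$ is trivial on $E'^\times$ modulo principal units. As $\sigma^{p^m}\to1$ and $ef$ is prime to $p$, it follows that $w(\sigma(u_\alpha)/u_\alpha-1)>0$. Replacing the $u_\alpha$ by high $p$-power powers, we may assume that they lie in $E'^p$ and that $w(\sigma(u_\alpha)/u_\alpha-1)\ge2$. Then (F1) and (F2) pass from $E$ to $E'$, coordinate by coordinate, with the same~$\eta$.
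\end{proof}

\subsection{Kummer classes}
We need the Artin--Schreier equation which corresponds to the first entry of our product. The answer is the leading term of a familiar explicit reciprocity formula (compare~\cite{Vo}). We give a direct proof.

\begin{lem}\label{lem-kummer}
Let $z$ be $t$ or $s^pt$, and let $\chi$ be the Kummer character of $1-z^\sharp$. There is $Y\in E^\sep$ such that $\sigma(Y)=Y-\chi(\sigma)$ for all $\sigma\in H$, and
\[ w\big(Y^p-Y-\mu^{-1}\ell(z)\big)\ge0\, . \]
\end{lem}

\begin{proof}
Put $r=(z^{1/p})^\sharp\in\cF_\infty$ and $\varpi=\zeta_p-1$. The element $1-r$ is a unit. Define $\beta$ by $1+\beta=(1-r^p)^{1/p}/(1-r)$. Since $\frac1p\binom pk\equiv(-1)^{k-1}/k$ modulo $p$, we have
\[ (1+\beta)^p=1+p\lambda\qquad\text{with}\qquad\lambda\equiv\ell(r)\pmod p\, . \]
Let $u=\sum_{k=1}^{p-1}\frac1p\binom pk\beta^k$. Then $\beta^p=p(\lambda-u)$, so $\beta\in\m$. As $u/\beta\equiv1$ modulo $\beta$, we have $u^p\equiv\beta^p$ modulo $p^2$. Thus
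\begin{equation}\label{eq-u}
u^p/(-p)\equiv u-\ell(r)\pmod p\, .
\end{equation}
For $\sigma\in H$ we have $\sigma(1+\beta)=\zeta_p^{\chi(\sigma)}(1+\beta)$, and so
\begin{equation}\label{eq-sigmau}
\sigma(u)-u\equiv\chi(\sigma)\,\varpi\pmod{\varpi\m}\, .
\end{equation}

Choose $U\in\cO^\flat$ with $U^\sharp=u$, and put $Z=U/\pi$. Since $p$ is odd, we have $p\in\varpi^2\cO$, and therefore $(\pi^\sharp)^{p-1}/(-p)\equiv1$ modulo $\varpi$. So~\eqref{eq-u} gives $U^p/\pi^{p-1}\equiv U-\ell(z^{1/p})$ modulo $\pi$. Together with~\eqref{eq-sigmau}, this shows that
\[ Z^p-Z\equiv-\ell(z^{1/p})/\pi\pmod{\cO^\flat}\, ,\qquad \sigma(Z)-Z\equiv\chi(\sigma)\pmod{\m^\flat}\, . \]

Let $Y_0\in E^\sep$ satisfy $Y_0^p-Y_0=\ell(z)/\mu$. Then $\varphi-1$ maps $Y_0+Z^p$ into $\cO^\flat$, so $Y_0+Z^p\in\cO^\flat$. If $\sigma$ lies in the inertia subgroup of $H$, it fixes this element modulo~$\m^\flat$. Hence the character $\sigma\mapsto\sigma(Y_0)-Y_0+\chi(\sigma)$ of $H$ is unramified. It is therefore of the form $\sigma\mapsto\sigma(Y_1)-Y_1$, with $Y_1^p-Y_1$ in the valuation ring of $E$. Take $Y=Y_0-Y_1$.
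\end{proof}

\subsection{Proof of Theorem~\ref{thm-local}}
Put $a=\chi_{(1-x)(1-xy^p)}$ and $c=\chi_x$. The character $c$ is non-zero, and it lifts to $\Z/p^2$ because $\zeta_{p^2}\in\cF$. Also,
\begin{equation}\label{eq-norm}
(1-x)(1-xy^p)=\operatorname{N}_{\cF(x^{1/p})/\cF}\big((1-x^{1/p})(1-x^{1/p}y)\big)\, .
\end{equation}
So the product is defined, by Lemma~\ref{lem-defined}.

Let $\eta_0$ be as in Theorem~\ref{thm-algebraic}. In case (A), take $N$ so large that $p^N\ge1/\eta_0$ and Proposition~\ref{prop-frame} applies with $\eta=\eta_0$. Suppose that the product vanishes over an extension $\cF'$ of degree prime to $p$. Let $\rho\colon G_{\cF'}\to\U(\f_p)$ have first diagonal $(a,c,\ldots,c)$.

By the additive form of Hilbert's Theorem 90, applied one diagonal at a time, there is $W\in\U(E^\sep)$ with $\sigma(W)=\rho(\sigma)^{-1}W$ for all $\sigma\in H'$. Multiplying $W$ on the right by an element of $\U(E')$, we can add arbitrary elements of $E'$ to its first diagonal. As $c$ is trivial on $H'$, we may thus assume that $W_{i,i+1}=0$ for $i\ge1$. We may also assume that $W_{01}$ is the sum of the two elements $Y$ provided by Lemma~\ref{lem-kummer}. Put
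\[ \Phi=W^{-1}\varphi(W)\, ,\qquad M_\sigma=W^{-1}\rho(\sigma)\,\sigma(W)\quad(\sigma\in G_{\cF'})\, . \]
Then $M_{\sigma\sigma'}=M_\sigma\,\sigma(M_{\sigma'})$, and $M_\sigma=1$ for $\sigma\in H'$. So $M_\sigma$ lies in $\U(E')$ and depends only on the image of $\sigma$ in $\Gamma$. Since $\varphi$ fixes $\rho(\sigma)$, we also have $\Phi\in\U(E')$ and $M_\sigma\,\sigma(\Phi)=\Phi\,\varphi(M_\sigma)$.

Take $G=M_\gamma$ and $T=M_\tau$. We have just checked (S1). Property (S2) holds because $v\mapsto M_\sigma\sigma(v)$ is an action of $\Gamma$. Property (S3) follows from Lemmas~\ref{lem-omega} and~\ref{lem-kummer}, together with $c(\gamma)=1$ and $c(\tau)=0$. So we have a solution over the $\eta_0$-frame $E'$, in contradiction with Theorem~\ref{thm-algebraic}. \qed

\section{Function fields}\label{sec-global}

A subfield of $\cF$ need not contain $x$, $y$, or any non-trivial $p$-th root of unity. But the data of Lemma~\ref{lem-defined} consist of two characters, and these can be approximated.

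\begin{prop}\label{prop-descent}
Let $\cF$ be as in Theorem~\ref{thm-local}, and let $\cF_0$ be the closure of $\Q(\zeta_{p^2},x,y)$ in $\cF$. Let $F\subset\cF$ be a subfield which contains a dense subfield $F_0$ of $\cF_0$. Then $F$ satisfies the conclusion of Theorem~\ref{thm-function}.
\end{prop}

\begin{proof}
By Theorem~\ref{thm-saltman}, there is $\tilde c\in\h^1(G_{F_0},\Z/p^2)$ whose restriction to $\cF_0$ is the Kummer character of $x$ of order $p^2$. Let $c$ be its reduction modulo $p$, and let $F_1/F_0$ be the extension cut out by $c$. Then $F_1\otimes_{F_0}\cF_0=\cF_0(x^{1/p})$ is a field, and it is a completion of $F_1$.

By Theorem~\ref{thm-saltman} again, there is $g\in\h^1(G_{F_1},\f_p)$ which restricts to the Kummer character of $(1-x^{1/p})(1-x^{1/p}y)$. Put $a=\cores(g)$. By Lemma~\ref{lem-defined}, the product $\langle a,c,\ldots,c\rangle$ is defined over $F_0$, and hence over $F$. By~\eqref{eq-norm}, its restriction to $\cF$ is the product of Theorem~\ref{thm-local}.

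Let $F'/F$ have finite degree prime to $p$. Then $F'\otimes_F\cF$ is a product of fields, and one of them has degree prime to $p$ over $\cF$. The Massey product does not vanish over that field, so it does not vanish over $F'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-function}]
In case (i), enlarge $K$ inside $F$ so that $r=2$. Extend the $p$-adic valuation of $\Q$ to $K$, and let $k=C$ be the completed algebraic closure of $K$. In case (ii), embed $K$ in a complete discretely valued field $k$ with perfect residue field of characteristic~$p$.

Write $F=K(V)$, with $V$ smooth, affine and integral over $K$. Choose a closed point of $V$, and local parameters $x_1,\ldots,x_r\in K[V]$ at this point. After a finite extension of $k$, we may regard the point as an element of $V(k)$. The map $(x_1,\ldots,x_r)$ is \'etale there, so it has an analytic inverse on a small polydisc around the origin. After dividing the $x_i$ by a power of $p$, we obtain a homomorphism of $K$-algebras to the Tate algebra,
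\[ K[V]\longrightarrow k\langle X_1,\ldots,X_r\rangle\, ,\qquad x_i\longmapsto X_i\, . \]

In case (i), take $\cF$ of type (G) and put $\zeta=\zeta_{p^2}$. In case (ii), take $\cF$ of type (A), for this field $k$, and put $\zeta=y$. Now substitute
\[ X_1=\zeta+px\, ,\qquad\text{and also}\quad X_2=y\ \text{ in case (i)}\, . \]
This gives a homomorphism $K[V]\to\cF$. It is injective on $K[x_1,\ldots,x_r]$, over which the domain $K[V]$ is algebraic, so it is injective. Thus $F$ embeds in $\cF$.

Let $F_0=\Q(x_1,\ldots,x_r)\subset\cF_0$. Since $p$ is odd, any $p$-power root of unity $\zeta'\ne\zeta$ satisfies
\[ |\zeta-\zeta'|\ge|p|^{1/(p-1)}>|p|=|x_1-\zeta|\, . \]
By Krasner's Lemma, the closure of $F_0$ contains $\zeta$. It then contains $x$ and $y$, so it equals $\cF_0$. We conclude by Proposition~\ref{prop-descent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-fg}]
It remains to prove (3) $\Rightarrow$ (1). If $F$ is not a number field, it has transcendence degree $1$ over a subfield $K=\Q(z_1,\ldots,z_m)$, where $m\ge0$ and the $z_i$ are algebraically independent. The $p$-adic Gauss valuation of $K$ is discrete. So Theorem~\ref{thm-function}(ii) applies, and (3) fails.
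\end{proof}

Recall that a {\em splitting variety} for a Massey product over $F$ is a variety which has a point over an extension of $F$ exactly when the product vanishes over that extension.

\begin{coro}\label{coro-final}
Let $p$ be an odd prime.
\begin{enumerate}
\item Let $F$ be finitely generated over an algebraically closed field $K$ of characteristic~$0$. Then $F$ satisfies the Massey Vanishing Conjecture modulo $p$ if and only if $F/K$ has transcendence degree at most $1$.
\item Let $F$ be as in Theorem~\ref{thm-function}. Every closed point of a splitting variety for the product given there has degree divisible by $p$.
\item For such an $F$, the conjecture fails modulo $p$ over the fixed field of a Sylow $p$-subgroup of $G_F$.
\end{enumerate}
\end{coro}

\begin{proof}
In (1), if the transcendence degree is at most $1$, then $\h^2(G_F,\f_p)=0$ by Tsen's Theorem. Otherwise Theorem~\ref{thm-function}(i) applies. Part (2) is a restatement of that Theorem. For (3), the product remains defined over the fixed field. If it vanished there, it would vanish over a finite subextension, and the degree of such a subextension is prime to~$p$.
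\end{proof}

\end{document}
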